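\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\zo}{\{0,1\}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\hmin}{H_{\min}}
\newcommand{\nn}{\mathsf n}
\newcommand{\PP}{\mathsf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\snorm}[1]{\lVert #1\rVert_{\star}}

\title{Matrix Samplers with Optimal Sample Complexity and\\ Quantum-Proof Extractors for Every Min-Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
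\begin{document}
\maketitle

\begin{abstract}
We construct explicit strong matrix samplers on $\zo^m$ that, for dimension $D$, accuracy $\varepsilon$ and failure probability $\delta\le\varepsilon$, use
\[
 m+O\bigl(\log(D/\delta)\log\log(1/\varepsilon)\bigr)\text{ random bits and }O\bigl(\varepsilon^{-2}\log(D/\delta)\bigr)\text{ samples}.
\]
The number of samples is optimal. For this number of samples, Cheng and Wu (2026) need a factor $\log(\varepsilon^{-1}\log(D/\delta))$ where we have $\log\log(1/\varepsilon)$. With $m+O_\alpha(\log(D/\delta))$ random bits we take $O(\varepsilon^{-2-\alpha}\log(D/\delta))$ samples, so their exponent $1+\alpha$ on $\log(D/\delta)$ drops to $1$. Both bounds are new already for scalar functions.

We also construct strong quantum-proof extractors with seed length $O(\log n)$ that extract any constant fraction of the conditional min-entropy $k$, for every $k$ and every constant or inverse-polylogarithmic error. For $k=\omega(\log n)$, this was known only when $k=\Omega(n)$. Both constructions are analyzed through a dimension-free notion of matrix sampler, which we prove equivalent to quantum-proof extraction in the conditional min-entropy model.
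\end{abstract}

\section{Introduction}
An averaging sampler chooses a few points of a large domain so that the average of any bounded function over those points is likely to be close to its mean. Its two costs are the number of points and the number of random bits. Random constructions make both costs optimal at once. We study how close an explicit construction can come, when the function takes matrix values.

\paragraph{Scalar and matrix samplers.}
Matrix errors are measured in operator norm. We work throughout with strong samplers, whose test may change from one sample to the next.

\begin{definition}[Strong matrix samplers~\cite{XZ,CW}]
A map $F:\zo^r\times[t]\to\zo^m$ is a strong $D$-dimensional $(\delta,\varepsilon)$ matrix sampler if, for all $f_1,\dots,f_t:\zo^m\to\mathbb C^{D\times D}$ with $\norm{f_i(z)}\le1$,
\[
 \Pr_x\Bigl[\bigl\lVert\E_i\bigl(f_i(F(x,i))-\E_zf_i(z)\bigr)\bigr\rVert>\varepsilon\Bigr]\le\delta.
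\]
\end{definition}

Put $\Lambda=\log(2D/\delta)$ and let $\delta\le\varepsilon\le1/2$. Every such sampler has $r\ge m+\Lambda-2$ and $t=\Omega(\Lambda/\varepsilon^2)$~\cite[Lemma~7.2]{CW}. To match both bounds explicitly up to constant factors is a long-standing problem, even for $D=1$~\cite[Open Problem~4.24]{Vad}. Expander walks attain the optimal $t$ with $r=m+O(\Lambda/\varepsilon^2)$~\cite{GLSS}. For $D=1$, Gopalan, Kane, and Meka~\cite{GKM} attain it with $r=O((m+\Lambda)\log^2(m+\Lambda))$. Xun and Zuckerman~\cite{XZ} gave two scalar samplers. The first has $r=m+O_\alpha(\Lambda)$ and $t=O((\Lambda/\varepsilon^2)^{1+\alpha})$. The second has optimal $t$ and $r=m+O(\Lambda\log(\Lambda/\varepsilon))$. Cheng and Wu~\cite{CW} recently obtained both sets of parameters in every dimension.

\paragraph{Extraction against quantum side information.}
Scalar samplers are equivalent to extractors~\cite{Zuc}, and the samplers of Cheng and Wu come from extractors that resist a quantum adversary. A classical--quantum state $\rho_{XE}$ is given by matrices $\rho_x\succeq0$ of total trace one. It has $\hmin(X\mid E)\ge k$ exactly when $\rho_x\preceq2^{-k}\sigma$ for some density matrix $\sigma$ and all $x$~\cite{KRS}.

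\begin{definition}[Quantum-proof extractors~\cite{DPVR}]
A map $\Ext:\zo^n\times\zo^d\to\zo^m$ is a strong quantum-proof $(k,\eta)$ extractor if the following holds. Whenever $\hmin(X\mid E)\ge k$ and $Y$ is an independent uniform seed, the state $\rho_{\Ext(X,Y)YE}$ is within trace distance $\eta$ of $2^{-m-d}I\otimes\rho_E$.
\end{definition}

Classically, a seed of $O(\log n)$ bits extracts a constant fraction of the entropy from every source. Lu, Reingold, Vadhan, and Wigderson~\cite{LRVW} proved this for constant error. Guruswami, Umans, and Vadhan~\cite{GUV} reached seed length $O(\log(n/\eta))$ for all errors. Less is known in the quantum setting. Trevisan's extractor is quantum-proof~\cite{Tre,DPVR}, but with a logarithmic seed it needs $k=n^{\Omega(1)}$ and outputs only $k^{1-\Omega(1)}$ bits. Ben-Aroya and Ta-Shma~\cite{BT} obtained linear output from a logarithmic seed at entropy rates above $1/2$, and Cheng and Wu~\cite{CW} at every constant rate. A manuscript announcing the general case~\cite{CCVW} was withdrawn.

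\paragraph{Remaining gaps.}
The correspondence in~\cite{CW} turns quantum-proof extractors into matrix samplers. Its converse gives security only against adversaries with bounded storage. We therefore ask:
\begin{quote}\emph{Which samplers are equivalent to quantum-proof extractors? How little randomness suffices for the optimal number of samples? Does a logarithmic seed suffice at every min-entropy?}\end{quote}

\subsection{Our Results}
\paragraph{The correspondence.}
We count bad eigenvalues instead of bad random strings. For a Hermitian $D\times D$ matrix $A$, let $\nn_s(A)$ be the number of eigenvalues of $A$ that exceed $s$. When $A$ is random, put $\PP[A>s]=\E\,\nn_s(A)/D$.

\begin{definition}[Tracial samplers]\label{def:tracial}
A map $F:\zo^n\times\zo^d\to\zo^m$ is a $(\delta,\varepsilon)$ \emph{tracial sampler} if, for every $D$ and all $D\times D$ tests $0\preceq M_{y,z}\preceq I$, the deviation
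\[
 A_x=\E_y\bigl(M_{y,F(x,y)}-\E_zM_{y,z}\bigr)
\]
satisfies $\PP_x[A_x>\varepsilon]\le\delta$.
\end{definition}

\begin{theorem}[Extractor--tracial sampler correspondence]\label{thm:corr}\leavevmode
\begin{enumerate}
\item A strong quantum-proof $(k,\eta)$ extractor on $n$ bits is a $(2^{k-n},\eta)$ tracial sampler.
\item A $(\delta,\varepsilon)$ tracial sampler on $n$ bits is a strong quantum-proof $(n-a,\varepsilon+4\sqrt{2^a\delta})$ extractor for every $a$.
\item A $(\delta,\varepsilon)$ tracial sampler is a strong $D$-dimensional $(2D\delta,2\varepsilon)$ matrix sampler for every $D$.
\end{enumerate}
\end{theorem}
Part~(1) is essentially the argument of~\cite{CW}. The new direction is part~(2), which places no bound on the adversary's storage. Berta, Fawzi, and Scholz~\cite{BFS} gave a different dimension-free characterization, through completely bounded norms.

\paragraph{Strong matrix samplers.}
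Our main result improves~\cite[Theorem~1.6 and Corollary~7.1]{CW}. Its hidden constants are absolute, so $\alpha$ may depend on the other parameters.

\begin{theorem}[Strong matrix sampling]\label{thm:sampler}
Let $m,D\ge1$, $0<\delta,\varepsilon\le1/2$ and $0<\alpha\le1/3$, and put $\Lambda=\log(2D/\delta)$. There is an explicit strong $D$-dimensional $(\delta,\varepsilon)$ matrix sampler on $\zo^m$ with
\[
 r=m+O\bigl(\Lambda\log(1/\alpha)+\log(1/\varepsilon)\bigr),\qquad t=O(\Lambda\varepsilon^{-2-\alpha}).
\]
In particular, for $\delta\le\varepsilon$, the choice $\alpha=1/(3\log(1/\varepsilon))$ gives
\[
 r=m+O\bigl(\Lambda\log\log(1/\varepsilon)\bigr),\qquad t=O(\Lambda/\varepsilon^2).
\]
Each sample is computable in time polynomial in $m+\Lambda+\log(1/\varepsilon)$.
\end{theorem}
Both $r-m$ and $t$ now have the optimal dependence on $D$ and $\delta$. At the optimal $t$, the excess factor in $r-m$ is at least exponentially smaller than before. See Table~\ref{tab:samplers}.

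\begin{table}[htb]
\centering\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{lll}
\toprule
Reference & Overhead $r-m$ & Samples $t$\\
\midrule
Lower bound~\cite{CW} & $\Lambda-2$ & $\Omega(\Lambda\varepsilon^{-2})$\\
\midrule
\cite[Thm.~1.6]{CW} & $O_\alpha(\Lambda)$ & $O_\alpha(\Lambda^{1+\alpha}\varepsilon^{-2-\alpha}/\log(\Lambda/\varepsilon))$\\
Theorem~\ref{thm:sampler} & $O(\Lambda\log(1/\alpha))$ & $O(\Lambda\varepsilon^{-2-\alpha})$\\
\midrule
\cite[Cor.~7.1]{CW}; \cite{XZ} for $D=1$ & $O(\Lambda\log(\Lambda/\varepsilon))$ & $O(\Lambda\varepsilon^{-2})$\\
Theorem~\ref{thm:sampler} & $O(\Lambda\log\log(1/\varepsilon))$ & $O(\Lambda\varepsilon^{-2})$\\
\bottomrule
\end{tabular}
\caption{Strong matrix samplers for $\delta\le\varepsilon\le1/2$.}\label{tab:samplers}
\end{table}

\paragraph{Extractors with optimal seed length.}
The same construction improves~\cite[Theorem~1.7]{CW}.

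\begin{theorem}\label{thm:deficiency}
Let $0\le a\le n$, $0<\eta\le1/2$ and $0<\alpha\le1/3$, and put $\bar a=a+\log(1/\eta)$. There is an explicit strong quantum-proof $(n-a,\eta)$ extractor on $n$ bits with
\[
 d\le\log\bar a+(2+\alpha)\log(1/\eta)+O(1),\qquad m\ge n-O(\bar a\log(1/\alpha)).
\]
\end{theorem}
For $a\ge\log(1/\eta)$ we thus get $d\le\log a+2\log(1/\eta)+O(1)$ with output loss $O(a\log\log(1/\eta))$. This seed length is within an additive constant of the classical lower bound~\cite{RT}.

\paragraph{Quantum-proof extractors for every min-entropy.}
Finally, we remove the constant-rate hypothesis of~\cite[Theorem~1.8]{CW} for moderate errors. This gives the quantum counterpart of the theorem in~\cite{LRVW}.

\begin{theorem}\label{thm:all}
Fix constants $0<\theta<1$ and $c\ge1$. For all $n\ge2$, $0\le k\le n$ and $(\log n)^{-c}\le\eta\le1/2$, there is an explicit strong quantum-proof $(k,\eta)$ extractor on $n$ bits with
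\[
 d=O_{\theta,c}(\log n),\qquad m\ge(1-\theta)k-O(\log(1/\eta)).
\]
\end{theorem}

Two natural targets remain open. We do not obtain $r=m+O(\Lambda)$ and $t=O(\Lambda/\varepsilon^2)$ together with absolute constants; we miss this by the factor $\log\log(1/\varepsilon)$. Also, Theorem~\ref{thm:all} does not reach inverse-polynomial error.

\subsection{Technical Overview}
\paragraph{From eigenvalue counts to conditional min-entropy.}
A tracial sampler directly handles sources with $\rho_x\preceq2^{-k}I/D$. For a general reference state $\sigma$, we split an eigenbasis of $\sigma$ into blocks of doubling size. Using Schur complements, we delete a few directions from each block in turn. The deviation is small on what remains, and the deleted directions have small weight under $\sigma$. The construction resembles Cuculescu's projections~\cite{Cuc}. By minimax, it also turns a bound on the number of large eigenvalues into an operator inequality, which lets us compose condensers.

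\paragraph{Extraction at every min-entropy.}
We first show that a version of the Ta-Shma--Umans--Zuckerman condenser~\cite{TUZ} is quantum-proof. This handles small $k$. For large $k$ we follow the classical plan of~\cite{NT,LRVW}. We list candidate ways to split the source into two blocks, extract from each split, and merge the results with a low-degree polynomial. Our list has polylogarithmic size and comes from a randomly pruned tree of Reed--Solomon symbols. The obstacle is that the events ``this symbol is predictable'' are now noncommuting projections. We prove that these projections approximately commute on the part of the state where every candidate fails.

\paragraph{Shrinking the sum and the alphabet together.}
The sampler uses iterated dimension and alphabet reduction, ideas developed for scalar tests in~\cite{KMN,CRSW,GMRTV,GKM}. We keep a sum of $aK^{16}$ matrices, where $a\approx\Lambda$, and each matrix depends on one of $K^{88}$ symbols. One round combines the terms into groups and gives each group a short random menu of assignments. This replaces $K$ by about $K^{2/3}$ at the cost of $O(a+\log K)$ random bits. The alphabet shrinks with the number of terms, so no inner iteration is needed. A constant-factor loss in variance per round would spoil the optimal sample count. We avoid it by conjugating each group by a contraction close to the identity, which restores the variance bound exactly.

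\section{Preliminaries}
Logarithms are base two, and logarithmic factors inside $O(\cdot)$ are at least one. Unspecified distributions are uniform. An explicit extractor or condenser is one computable in polynomial time.

\subsection{Matrix inequalities and lists}
In a matrix inequality, a scalar $s$ stands for $sI$. We write $|X|^2=X^*X$, and $\norm X_F$ is the Frobenius norm. For Hermitian $A$, the matrix $\one[A>s]$ is a spectral projection and $A|_V$ is the compression to a subspace $V$. For a projection $P$, put $P^\perp=I-P$. The Courant--Fischer theorem gives
\begin{gather}
 A\preceq B+B'\ \Longrightarrow\ \nn_{s+s'}(A)\le\nn_s(B)+\nn_{s'}(B'),\label{eq:union}\\
 \nn_s(A|_V)\le\nn_s(A)\le\nn_s(A|_V)+\operatorname{codim}V.\label{eq:interlace}
\end{gather}
Thus $\PP$ obeys a union bound as well as Markov's inequality, and we use both freely. We also use $|\sum_{i=1}^sX_i|^2\preceq s\sum_i|X_i|^2$. In particular,
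\begin{equation}\label{eq:pinch}
 M\preceq2PMP+2P^\perp MP^\perp\qquad(M\succeq0).
\end{equation}

A \emph{list of size $K$} is a family $(L_z)$ with $0\preceq L_z\preceq I$ and $\sum_zL_z\preceq K$. Let $S_z\succeq0$ and $\sum_zS_z\preceq K$. \emph{Rounding $(S_z)$ at $\kappa$} produces the list $P_z=\one[S_z>\kappa]$ of size $K/\kappa$. By~\eqref{eq:pinch},
\begin{equation}\label{eq:round}
 0\preceq M\preceq I,\quad M\preceq S_z\quad\Longrightarrow\quad M\preceq2\kappa+2P_z.
\end{equation}

\subsection{Known constructions}
\begin{theorem}\label{thm:known}
For $0<\eta\le1/2$, there are explicit strong quantum-proof $(k,\eta)$ extractors from $n$ bits to $m$ bits with each of the following sets of parameters.
\begin{enumerate}
\item[(a)] $k=m+O(\log(1/\eta))$ and $d\le2m+O(\log(n/\eta))$ \textup{(\cite[Theorem~10]{TSSR}; see \cite[Lemma~5.2]{CW})}.
\item[(b)] $k=m+O(\log(1/\eta))$ and $d=O(\log^3(n/\eta))$ \textup{\cite{DPVR}}.
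\item[(c)] $k=n-a$, $m=n-O(a+\log(1/\eta))$ and $d=O(\log(a/\eta))$, for $a\ge1$ \textup{\cite[Theorem~1.7]{CW}}.
\item[(d)] $k=\mu n$, $m=\Omega_\mu(n)$ and $d=O_\mu(\log(n/\eta))$, for constant $0<\mu<1$, large $n$ and $\log(n/\eta)\le c_\mu n$ \textup{\cite[Theorem~1.8]{CW}}.
\end{enumerate}
\end{theorem}

Polynomial evaluation generates $P$ uniform, $\ell$-wise independent $w$-bit strings from $\ell\max\{w,\lceil\log P\rceil\}$ bits. If every $\ell$ of the strings need only be $\beta$-close to uniform in total variation, then $O(\ell w+\log P+\log(1/\beta))$ bits suffice~\cite{NN,AGHP}. In both cases each string is computable in time polynomial in the number of random bits.

\section{The Extractor--Tracial Sampler Correspondence}
A finite family of Hermitian matrices $(A_x)$ is \emph{$(K,s)$-sparse} if $\sum_x\nn_s(A_x|_V)\le K\dim V$ for every subspace $V$. Compressions of tests are tests, and compressions of lists are lists. So an eigenvalue count that holds in every dimension for all tests, or for all lists of a given size, implies sparsity.

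\begin{lemma}\label{lem:weights}
Let $(A_x)$ be $(K,s)$-sparse, where $s>0$. For every density matrix $\sigma$ there are projections $\Pi_x$ with $\Pi_x^\perp A_x\Pi_x^\perp\preceq s$ and $\sum_x\Tr(\sigma\Pi_x)\le4K$.
\end{lemma}
\begin{proof}
By compactness, it suffices to prove the conclusion with an arbitrary $s'>s$ in place of $s$. Let $e_1,e_2,\dots$ be an orthonormal eigenbasis of $\sigma$, with eigenvalues $\sigma_1\ge\sigma_2\ge\cdots$. Put $W_i=\operatorname{span}\{e_j:2^i\le j<2^{i+1}\}$ and $V_i=W_0\oplus\dots\oplus W_i$.

Fix $x$ and put $Q=s'-A_x$. We choose $W_i'\subseteq W_i$ inductively so that $Q$ is positive definite on $G_i=W_0'\oplus\dots\oplus W_i'$. By~\eqref{eq:interlace}, the compression of $Q$ to $G_{i-1}\oplus W_i$ has at most $\nn_s(A_x|_{V_i})$ nonpositive eigenvalues. Its block on $G_{i-1}$ is positive definite. Hence the Schur complement of that block, a Hermitian matrix on $W_i$, has the same number of nonpositive eigenvalues. Let $W_i'$ be the positive spectral subspace of this Schur complement. Then $Q$ is positive definite on $G_i$, and $W_i'$ has codimension at most $\nn_s(A_x|_{V_i})$ in $W_i$.

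Let $\Pi_x$ project onto $\bigoplus_i(W_i\ominus W_i')$. Then $\Pi_x^\perp A_x\Pi_x^\perp\preceq s'$, and
\[
 \sum_x\Tr(\sigma\Pi_x)\le\sum_{i\ge0}\sigma_{2^i}\cdot K2^{i+1}\le4K.
\]
The last step uses $2^{i-1}\sigma_{2^i}\le\sum_{2^{i-1}<j\le2^i}\sigma_j$ for $i\ge1$.
\end{proof}

We will use the decomposition
\begin{equation}\label{eq:three}
 A=\Pi^\perp A\Pi^\perp+\Pi A+\Pi^\perp A\Pi.
\end{equation}

\begin{lemma}\label{lem:list}
Let $(A_x)$ be $(K,s)$-sparse, with $\norm{A_x}\le1$ and $s>0$. There is a list $(L_x)$ of size $4K$ with $A_x\preceq2s+L_x/s$ for all $x$. If every $A_x\succeq0$, there is also a list of size $4K$ with $A_x\preceq2s+2L_x$.
\end{lemma}
\begin{proof}
Fix $\sigma$ and take $\Pi_x$ from Lemma~\ref{lem:weights}. For a unit vector $\psi$, equation~\eqref{eq:three} gives
\[
 \langle\psi,A_x\psi\rangle\le s+2\norm{\Pi_x\psi}\le2s+\norm{\Pi_x\psi}^2/s.
\]
If $A_x\succeq0$, then~\eqref{eq:pinch} gives $A_x\preceq2s+2\Pi_x$. In either case, the families $0\preceq L_x\preceq I$ that satisfy the required inequalities form a compact convex set. For each $\sigma$, some member has $\Tr(\sigma\sum_xL_x)\le4K$. By the minimax theorem, one member has this property for all $\sigma$.
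\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:corr}]
The seed and the output are classical. So the extraction error on a source $(\rho_x)$ is the maximum of $\sum_x\Tr(\rho_xA_x)$ over all tests, with $A_x$ as in Definition~\ref{def:tracial}.

For part~(1), suppose $N=\sum_x\nn_\eta(A_x)>2^kD$. Put $\rho_x=\one[A_x>\eta]/N$. Then $\rho_x\preceq2^{-k}I/D$ and $\sum_x\Tr(\rho_xA_x)>\eta$, a contradiction.

For part~(2), let $\rho_x\preceq2^{a-n}\sigma$. The family $(A_x)$ is $(\delta2^n,\varepsilon)$-sparse. The projections of Lemma~\ref{lem:weights} therefore satisfy $\sum_x\Tr(\rho_x\Pi_x)\le4\cdot2^a\delta$. The first term of~\eqref{eq:three} contributes at most $\varepsilon$ to the error. By Cauchy--Schwarz, each of the other two contributes at most $2\sqrt{2^a\delta}$.

For part~(3), use the $2D$-dimensional tests $M_{y,z}=\frac12\bigl(\begin{smallmatrix}I&f_y(z)\\f_y(z)^*&I\end{smallmatrix}\bigr)$. If the sampling error at $x$ has norm above $2\varepsilon$, then $\nn_\varepsilon(A_x)\ge1$. This has probability at most $2D\delta$.
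\end{proof}

\section{Matrix Concentration with Limited Independence}
In this section $H_1,\dots,H_P$ are finitely supported random Hermitian matrices. A \emph{word} is a product $H_{v_1}\cdots H_{v_p}$. The first lemma adds a variance term to the moment bound in~\cite[Section~6.2]{CW}. Its estimate for a single word is in the style of Buchholz~\cite{Buc}.

\begin{lemma}\label{lem:moment}
Suppose $\norm{H_v}\le M$ and $\E H_v^2\preceq\nu$ for all $v$.
\begin{enumerate}
\item Let a word of length $p$ contain $q$ distinct indices, each at least twice. If these $q$ matrices are independent, the expectation of the word has norm at most $\nu^qM^{p-2q}$.
\item If the $H_v$ have mean zero and are $2\ell$-wise independent, then
\[
 \E\Bigl(\sum_vH_v\Bigr)^{2\ell}\preceq\bigl(3\max\{\ell P\nu,\ \ell^2M^2\}\bigr)^\ell.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For part~(1), let $\Omega_v$ be the probability space of $H_v$. View $H_v$ as a multiplication operator on $\mathbb C^D\otimes\bigotimes_uL^2(\Omega_u)$. Let $\mathsf E_v$ project onto the functions that do not depend on coordinate $v$. The expectation of the word is its compression by $\prod_v\mathsf E_v$. The projection $\mathsf E_v$ commutes with $H_u$ for $u\ne v$. So we may replace the first occurrence of $H_v$ by $\mathsf E_vH_v$ and the last by $H_v\mathsf E_v$. Both have norm $\norm{\E H_v^2}^{1/2}\le\sqrt\nu$.

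For part~(2), expand the power. A word in which some index occurs once has mean zero. At most $P^q\ell^{2\ell}/q!$ words have exactly $q\le\ell$ distinct indices. By part~(1), the expectation has norm at most
\[
 \sum_{q=1}^\ell\frac{\ell^q}{q!}(\ell P\nu)^q(\ell M)^{2\ell-2q}\le e^\ell\max\{\ell P\nu,\ell^2M^2\}^\ell.\qedhere
\]
\end{proof}

As in~\cite{XZ}, almost independence gives a cheap sampler at a polynomial loss in accuracy.

\begin{lemma}\label{lem:coarse}
Fix a constant $c$. Let $a\ge1$ be an integer, $L\ge2$, $P\le aL^c$ and $w\le c\log L$. From $O_c(a+\log L)$ random bits one can explicitly generate $\omega_1,\dots,\omega_P\in\zo^w$ with the following property. For all Hermitian-valued functions $H_v$ on $\zo^w$ with $\E H_v=0$, $\E H_v^2\preceq\nu$ and $\norm{H_v}\le M$,
\[
 \PP\Bigl[\sum_vH_v(\omega_v)>2L\bigl(\sqrt{aP\nu}+aM\bigr)\Bigr]\le2^{-a}/L.
\]
\end{lemma}
\begin{proof}
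Put $\ell=\lceil a/\log L\rceil\le a$ and $\beta=L^{-(2c+2)\ell}/8$. Generate the strings so that every $2\ell$ of them are $\beta$-close to uniform. This takes $O_c(\ell\log L)=O_c(a+\log L)$ bits. The $2\ell$th moment differs from its value under independence by at most $2\beta(PM)^{2\ell}$ in norm. Lemma~\ref{lem:moment} and Markov's inequality bound the tail by
\[
 \bigl(3/(4L^2)\bigr)^\ell+2\beta L^{2c\ell}\le L^{-2\ell}\le2^{-a}/L.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:hit}
Let the matrices $0\preceq H_v\preceq I$ be $\ell$-wise independent, with $\E H_v\preceq\nu$. If $0<\theta\le1$ and $P\ge6\ell/\theta^2$, then $\PP[\frac1P\sum_vH_v>\theta]\le4(\nu/\theta^4)^\ell$.
\end{lemma}
\begin{proof}
Write $(\frac1P\sum_vH_v)^{2\ell}=U+V$, where $V$ collects the words with fewer than $\ell$ distinct indices. Both parts are Hermitian. For every outcome,
\[
 \norm V\le\binom P\ell(\ell/P)^{2\ell}\le(e\ell/P)^\ell\le\theta^{2\ell}/2.
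\]
Each word $W$ in $U$ has a suffix $W'$ with exactly $\ell$ distinct indices. Lemma~\ref{lem:moment}(1) gives $\E|W|^2\preceq\E|W'|^2\preceq\nu^\ell$. By convexity, $\E U^2\preceq\nu^\ell$. The tail is at most $\PP[U>\theta^{2\ell}/2]\le4\theta^{-4\ell}\nu^\ell$.
\end{proof}

\section{Extraction from Low-Entropy Sources}\label{sec:low}
In Sections~\ref{sec:low} and~\ref{sec:all}, the source length $n$ is sufficiently large and $\gamma=2^{-(\log n)^{1/4}}$. The sampler construction in Section~\ref{sec:samplers} does not depend on these two sections.

\subsection{Tracial condensers}
\begin{definition}
A map $C:\zo^n\times\zo^d\to\zo^m$ is a $(k,k',\eta)$ \emph{tracial condenser} if, in every dimension $D$, every list $(L_z)$ of size $2^{k'}$ satisfies $\sum_x\nn_\eta(\E_yL_{C(x,y)})\le2^kD$.
\end{definition}

\begin{lemma}\label{lem:compose}
Let $C$ be a $(k,k',\eta)$ tracial condenser with seed length $d$. The compositions below use independent seeds.
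\begin{enumerate}
\item If $C'$ is a $(k'-2,k'',\eta')$ tracial condenser, then $C'\circ C$ is a $(k,k'',2\eta+2\eta')$ tracial condenser.
\item If $\Ext$ is a strong quantum-proof $(k'-d-\log(4/\eta),\sqrt\eta)$ extractor, then $\Ext\circ C$ is a strong quantum-proof $(k+\log(1/\eta),10\sqrt\eta)$ extractor.
\end{enumerate}
\end{lemma}
\begin{proof}
For part~(1), take a list $L$ of size $2^{k''}$. Lemma~\ref{lem:list} gives a list $L'$ of size $2^{k'}$ with $\E_{y'}L_{C'(z,y')}\preceq2\eta'+2L_z'$. Apply the guarantee of $C$ to $L'$.

For part~(2), fix tests for $\Ext\circ C$. Each seed $y$ of $C$ defines tests for $\Ext$. Call their deviations $A_z^y$. By Theorem~\ref{thm:corr}(1) and Lemma~\ref{lem:list}, $A_z^y\preceq2\sqrt\eta+L_z^y/\sqrt\eta$ for a list $L^y$ of size $\eta2^{k'-d}$. Round $(\sum_yL_z^y)_z$ at $\eta$ to get a list $P$ of size $2^{k'}$. By~\eqref{eq:round}, $A_z^y\preceq4\sqrt\eta+2P_z/\sqrt\eta$. Hence $\Ext\circ C$ is a $(2^{k-n},6\sqrt\eta)$ tracial sampler, and Theorem~\ref{thm:corr}(2) applies.
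\end{proof}

\subsection{A nearly lossless condenser}
Following~\cite{TUZ}, we output the advice used in the reconstruction argument for Trevisan's extractor.

\begin{lemma}\label{lem:tuz}
There is an explicit map $C:\zo^n\times\zo^{O(\log n)}\to\zo^{\lceil\sqrt n\rceil}$ that is a $(k'+O(\log n),k',1/n)$ tracial condenser for every $0\le k'\le n^{1/20}$.
\end{lemma}
\begin{proof}
\emph{Construction.} Put $s=\lceil n^{1/10}\rceil$, $\kappa=n^{-2}$ and $m_0=\lceil\log(2/\kappa)\rceil$. Let $H$ be the extractor of Theorem~\ref{thm:known}(a) with output length $m_0$ and error $\kappa$. Its entropy threshold and its seed length $\ell$ are $O(\log n)$. Choose $\ell$-element sets $I_1,\dots,I_s\subseteq[d]$, with $d=O(\log n)$, whose pairwise intersections have size at most $\frac14\log n$. Such a design can be found in time polynomial in $n$~\cite{Tre}.

For $y\in\zo^d$, put $z_i=H(x,y|_{I_i})$. Let $\tau_i$ consist of the truth tables of $z_1,\dots,z_{i-1}$, where $z_j$ is viewed as a function of $y|_{I_i\cap I_j}$. Then $\tau_i$ depends only on $x$ and the bits of $y$ outside $I_i$. Moreover, $\tau_i$ and $y|_{I_i}$ determine $z_{<i}$. Output $o=(z_1,\dots,z_s,\tau_1,\dots,\tau_s)$, padded with zeroes. Its length before padding is at most $sm_0+s^2n^{1/4}m_0\le\sqrt n$.

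\emph{Predicting one symbol.} Fix a list $(L_o)$ of size $2^{k'}$. Let $S_{z_{\le i}}$ be the sum of $L_o$ over all $o$ beginning with $z_{\le i}$. Put $\Theta_i=\one[S_{z_{\le i}}>2^{k'-i}]$, so that $\Theta_0=0$. Telescoping gives
\[
 L_o^{1/2}=L_o^{1/2}\Theta_s^\perp+\sum_{i=1}^sV_{i,o},\qquad V_{i,o}=L_o^{1/2}\Theta_s\cdots\Theta_i\Theta_{i-1}^\perp.
\]
The first term has squared norm at most $2^{k'-s}\le\kappa$. Therefore
\begin{equation}\label{eq:tuz1}
 L_o\preceq(s+1)\Bigl(\kappa+\sum_i|V_{i,o}|^2\Bigr).
\end{equation}
Put $N_{z_i\mid z_{<i}}=\Theta_{i-1}^\perp\Theta_i\Theta_{i-1}^\perp$, which dominates $|V_{i,o}|^2$. For fixed $z_{<i}$ these matrices form a list of size $2$, because $\sum_{z_i}\Theta_i\preceq2^{i-k'}S_{z_{<i}}$.

\emph{Accounting for the advice.} Fix $i$. For each value $\tau$ of $\tau_i$, let $P_\tau=\one[\sum_{o:\tau_i=\tau}|V_{i,o}|^2>\kappa]$. Since $\Tr|V_{i,o}|^2\le\Tr L_o$, we have $\sum_\tau\rank P_\tau\le2^{k'}D/\kappa$. By~\eqref{eq:pinch},
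\begin{equation}\label{eq:tuz2}
 |V_{i,o}|^2\preceq2\kappa+2P_{\tau_i}N_{z_i\mid z_{<i}}P_{\tau_i}.
\end{equation}
Fix $\tau$, so that $z_{<i}$ is a function of $u=y|_{I_i}$. The compressions of $N_{z\mid z_{<i}(u)}$ to the range of $P_\tau$ are tests for $H$ whose means over $z$ are at most $\kappa$. Theorem~\ref{thm:corr}(1) gives
\[
 \sum_x\nn_{2\kappa}\bigl(\E_uP_\tau N_{H(x,u)\mid z_{<i}(u)}P_\tau\bigr)\le n^{O(1)}\rank P_\tau.
\]
Sum this bound over $\tau$, over $i$, and over the $n^{O(1)}$ settings of $y$ outside $I_i$. By~\eqref{eq:union}, \eqref{eq:tuz1} and~\eqref{eq:tuz2}, the matrices $\E_yL_{C(x,y)}$ have in total at most $n^{O(1)}2^{k'}D$ eigenvalues above $(s+1)(6s+1)\kappa\le1/n$.
\end{proof}

\begin{lemma}\label{lem:low}
For every $1\le m\le1/\gamma$, there is an explicit strong quantum-proof $(m+O(\log n),\gamma)$ extractor from $n$ bits to $m$ bits with seed length $O(\log n)$.
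\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:tuz} repeatedly until the length is at most $n_*=2^{(\log n)^{1/3}}$. This takes $O(\log\log n)$ steps, and the logarithms of the input lengths sum to $O(\log n)$. By Lemma~\ref{lem:compose}(1), the composition is a $(k'+O(\log n),k',\eta)$ tracial condenser for every $k'\le2/\gamma$. We may take $\eta=(\gamma/10)^2$, since the accumulated error is at most $(\log n)^{O(1)}/n_*$. The condition of Lemma~\ref{lem:tuz} holds at each step because $2/\gamma+O(\log n)\le n_*^{1/20}$.

Now apply Lemma~\ref{lem:compose}(2) with $k'=m+O(\log n)$ and the extractor of Theorem~\ref{thm:known}(b). That extractor has seed length $O(\log^3n_*)=O(\log n)$.
\end{proof}

\section{Extraction for Every Min-Entropy}\label{sec:all}
Fix a constant $c_0\ge1$ and put $\eta_0=(\log n)^{-c_0}$. Hidden constants in this section may depend on $c_0$. Let $\gamma^{-1/2}\le m\le n$, so that $m$ exceeds every fixed power of $\log n$.

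\subsection{Splitting the source}
\paragraph{Construction.}
Let $h=\Theta(\log\log n)$ be the least integer with $(6/7)^h\le\eta_0/(9\log^2n)$. Put $J=\lceil8(\log n)/h\rceil\le\log n$ and $T=\lceil(7/4)^h\rceil$.
\begin{enumerate}
\item \textbf{Children.} Pad a string $b$ to a length divisible by six, and read its halves $b_0,b_1$ as vectors over $\F_8$. The \emph{children} of $b$ are the eight strings $b_0+\lambda b_1$, $\lambda\in\F_8$. Each has length at most $|b|/2+3$, and any two of them determine $b$.
\item \textbf{Stages.} Put $B_0=x$. In stage $j=1,\dots,J$, grow the tree of depth $h$ with root $B_{j-1}$. Use a fresh seed $y_j$ of $6h$ bits to choose $T$ pairwise independent uniform leaves. Let $B_j$ be their concatenation.
\item \textbf{Candidates.} Fix $y=(y_1,\dots,y_J)$. The \emph{pieces} of $y$ are $B_J$ and the nodes of the $J$ trees, all viewed as functions of $x$. A \emph{candidate} of $y$ is a set $U$ of one to four pieces. Its value $U(x)$ is their concatenation, padded with zeroes to $4n$ bits.
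\end{enumerate}
The seed $y$ has $O(\log n)$ bits and $(\log n)^{O(1)}$ candidates. The lengths satisfy
\[
 |B_j|\le T(2^{-h}|B_{j-1}|+6)\le2^{-h/8}|B_{j-1}|+12\cdot2^h.
\]
So every piece has at most $n$ bits, and $|B_J|=O(2^h)\le m$.

Classically, the next lemma says that for a source with enough entropy, some candidate $U$ is likely to make $(U(X),X)$ a block source.

\begin{lemma}\label{lem:split}
Let $S_b,S_{x\mid b}\succeq0$ be $D\times D$ matrices with $\sum_bS_b\preceq2^{2m}$ and with $\sum_xS_{x\mid b}\preceq2^{2m}$ for every $b\in\zo^{4n}$. Suppose $0\preceq M_{x,y}\preceq I$ and
\begin{equation}\label{eq:hyp}
 M_{x,y}\preceq30\gamma+S_{U(x)}+S_{x\mid U(x)}
\end{equation}
for all $x,y$ and every candidate $U$ of $y$. Then $\sum_x\nn_{\eta_0}(\E_yM_{x,y})\le2^{7m}D$.
\end{lemma}
\begin{proof}
\emph{Projections.} First add $I$ to $S_b$ for each of the $2^m$ strings $b$ that vanish after position $m$. Let $\mathcal U$ be the set of all $n^{O(1)}$ candidates of all seeds. Say that $U'$ \emph{determines} $U$ if $U(x)$ is a function of $U'(x)$. For $U\in\mathcal U$, define
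\[
 \widehat S_U(x)=\sum_{\substack{U'\in\mathcal U\\U'\text{ determines }U}}\ \sum_{b\in\{U'(x'):\,U(x')=U(x)\}}S_b,
 \qquad P_U(x)=\one[\widehat S_U(x)>\gamma].
\]
The projection $P_U(x)$ depends on $x$ only through $U(x)$. Indexed by the values of $U$, these projections form a list of size $K=n^{O(1)}2^{2m}$. Candidates that determine each other have the same projections. We have $P_{B_J}=I$, and
\begin{equation}\label{eq:contain}
 \norm{S_{U'(x)}^{1/2}P_U(x)^\perp}\le\sqrt\gamma\qquad\text{whenever $U'$ determines $U$.}
\end{equation}

For a family of matrices $X=(X_x)$, define
\[
 \snorm X=\min_{X=X'+X''}\Bigl\{\max_x\norm{X_x'}+\Bigl(\frac1{2^{7m}D}\sum_x\norm{X_x''}_F^2\Bigr)^{1/2}\Bigr\}.
\]
This is a norm. It does not increase when $X$ is multiplied on either side by a family of contractions. Write $X\approx Y$ if $\snorm{X-Y}=O(\sqrt\gamma)$. Fix $y$, put $N=(M_{x,y}^{1/2})_x$, and suppress $x$ from the notation.

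\emph{A product rule.} We claim that if $U=U_1\cup U_2$ is a candidate of $y$, then
\begin{equation}\label{eq:product}
 NP_{U_1}P_{U_2}\approx NP_U.
\end{equation}
By~\eqref{eq:hyp}, there are contractions $C_0,C_1,C_2$ with $N=\sqrt{30\gamma}\,C_0+C_1S_{U(x)}^{1/2}+C_2S_{x\mid U(x)}^{1/2}$. Put $W=P_{U_1}P_{U_2}-P_U$. Then $\norm W\le2$, and~\eqref{eq:contain} gives $\norm{S_{U(x)}^{1/2}W}\le3\sqrt\gamma$. The matrix $W$ depends only on $b=U(x)$, and $b$ is equivalent to the pair $(U_1(x),U_2(x))$. Hence
\[
 \sum_x\norm{S_{x\mid U(x)}^{1/2}W}_F^2\le2^{2m}\sum_b\norm{W_b}_F^2\le2^{2m}\cdot2(K^2+K)D\le\gamma2^{7m}D.
\]
This proves~\eqref{eq:product}.

\emph{One node.} Fix a stage $j$ and write $B=B_j$. For an internal node $v$ of its tree, let $Q_v$ be the average of $P_c^\perp$ over the eight children $c$ of $v$. Put $f(s)=s(169-120s)/49$. Then $f(1)=1$, $f(7/8)=8/7$, and $0\le f\le\sqrt{3/2}$ on $[0,1]$. We claim that
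\begin{equation}\label{eq:node}
 NP_BP_v^\perp\approx NP_BQ_vf(Q_v).
\end{equation}
Expand $Q_vf(Q_v)$ into words of length at most three in the $P_c$. Apply~\eqref{eq:product} to each word, from left to right. If a word contains two distinct children, the resulting candidate and $\{B,v\}$ determine each other. So
\[
 NP_BQ_vf(Q_v)\approx\beta_0NP_B+\beta_1\sum_cNP_{\{B,c\}}+\beta_2NP_{\{B,v\}}
\]
for absolute constants $\beta_0,\beta_1,\beta_2$. To find them, substitute scalars $P_c\in\{0,1\}$ into the expansion. Setting none, one, or all of the $P_c$ to $1$ gives $\beta_0=1$, $\beta_0+\beta_1=1$, and $\beta_0+8\beta_1+\beta_2=0$. The right side is therefore $NP_B-NP_{\{B,v\}}\approx NP_BP_v^\perp$, as claimed.

\emph{One stage.} For a leaf $u$ with ancestors $v_0=B_{j-1},v_1,\dots,v_{h-1}$, put
\[
 \Phi_u=P_u^\perp f(Q_{v_{h-1}})\cdots f(Q_{v_0}),\qquad\norm{\Phi_u}^2\le(3/2)^h.
\]
Apply~\eqref{eq:node} one level at a time, starting at the root. The error at depth $i$ is multiplied by at most $(3/2)^{i/2}$. Thus $\snorm{NP_BP_{B_{j-1}}^\perp-NP_B\E_u\Phi_u}=O(2^h\sqrt\gamma)$.

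Let $u_1,\dots,u_T$ be the sampled leaves, and put $\Delta_j=\E_u\Phi_u-\frac1T\sum_i\Phi_{u_i}$. Since $B$ determines $u_i$, equation~\eqref{eq:product} gives $NP_BP_{u_i}^\perp\approx0$. Since $B_{j-1}$ determines $B$, it also gives $NP_BP_{B_{j-1}}\approx NP_{B_{j-1}}$. Therefore
\begin{equation}\label{eq:stage}
 \snorm{NP_{B_j}-NP_{B_{j-1}}-NP_{B_j}\Delta_j}=O(2^h\sqrt\gamma).
\end{equation}
The matrices $\Phi_u$ depend only on $x$ and $y_{<j}$. Pairwise independence of the leaves gives $\E_{y_j}|\Delta_j|^2\preceq(3/2)^h/T\le(6/7)^h$.

\emph{Total error.} We have $NP_{B_J}=N$. Also $NP_{B_0}\approx0$, since $\sum_x\Tr P_{B_0}(x)\le KD$. Summing~\eqref{eq:stage} over $j$ gives
\[
 N=\sum_jNP_{B_j}\Delta_j+X'+X'',\qquad\norm{X_x'}\le\xi,\qquad\sum_x\norm{X_x''}_F^2\le\xi^22^{7m}D,
\]
where $\xi=O(J2^h\sqrt\gamma)$, so that $\xi^2\le\eta_0/9$. Consequently,
\[
 \E_yM_{x,y}\preceq3J^2(6/7)^h+3\xi^2+3\E_y|X_x''|^2\preceq2\eta_0/3+3\E_y|X_x''|^2.
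\]
By Markov's inequality, the last terms have in total at most $9\xi^22^{7m}D/\eta_0\le2^{7m}D$ eigenvalues above $\eta_0/3$.
\end{proof}

\subsection{Merging the candidates}
Put $v=\lceil\sqrt{\log n}\rceil$. Choose a constant $g$ such that $\binom vg$ is at least the number of candidates of a seed, and put $\ell=g+1$. Let $q$ be the least power of two with $q-1\ge6\ell/\gamma^2$.

\begin{lemma}\label{lem:condense}
If $\log q$ divides $m$, there is an explicit $(7m,m/(2\ell),\eta_0)$ tracial condenser from $n$ bits to $m$ bits with seed length $O(\log n)$.
\end{lemma}
\begin{proof}
\emph{Construction.} Let $\Ext_1$ be the extractor of Theorem~\ref{thm:known}(b) from $4n$ bits to $m$ bits, with error $\gamma$. It has seed length $d_1=O(\log^3n)$. Let $\Ext_2$ be the extractor of Lemma~\ref{lem:low} with output length $d_1$. The seed of the condenser is $(y,w,\zeta)$, where $y$ is as above, $w$ is a seed for $\Ext_2$, and $\zeta\in\F_q^v$. It has $O(\log n)$ bits.

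Assign distinct $g$-element sets $I_U\subseteq[v]$ to the candidates $U$ of $y$. Identify $\zo^m$ with $\F_q^{m/\log q}$. Output
\[
 p(\zeta)=\sum_Uz_U\prod_{i\in I_U}\zeta_i,\qquad\text{where }z_U=\Ext_1\bigl(U(x),\Ext_2(x,w)\bigr).
\]

\emph{From the output to one candidate.} Fix a list $L$ of size $2^{m/(2\ell)}$. There are $2^{m\ell}$ polynomials $\varphi:\F_q\to\F_q^{m/\log q}$ of degree at most $g$. The values of a random one are $\ell$-wise independent and uniform. By Lemma~\ref{lem:hit}, the family $(\E_{\lambda\ne0}L_{\varphi(\lambda)})_\varphi$ is $(4\gamma^{-4\ell}2^{m/2},\gamma)$-sparse. Lemma~\ref{lem:list} bounds its members by $2\gamma+2L_\varphi'$ for a list $L'$. Round $(\sum_{\varphi(0)=z}L_\varphi')_z$ at $\gamma$. This gives a list $P$ of size $16\gamma^{-4\ell-1}2^{m/2}\le\gamma2^m$ with
\[
 \E_{\lambda\ne0}L_{\varphi(\lambda)}\preceq6\gamma+4P_{\varphi(0)}.
\]
Let $e_U$ be the indicator vector of $I_U$, so that $p(e_U)=z_U$. Take $\varphi(\lambda)=p(e_U+\lambda\zeta')$ and average over $\zeta'\in\F_q^v$. For every candidate $U$ we obtain
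\begin{equation}\label{eq:merge}
 \E_\zeta L_{p(\zeta)}\preceq6\gamma+4P_{z_U}.
\end{equation}

\emph{From one candidate to the source.} Put $G_b=\E_sP_{\Ext_1(b,s)}$. Since $\E_zP_z\preceq\gamma$, Theorem~\ref{thm:corr}(1) and Lemma~\ref{lem:list} give $G_b\preceq4\gamma+2L_b^{(1)}$, for a list of size $2^{m+O(\log n)}$. For each $b$, apply the same two results to $\Ext_2$ and the test $s\mapsto P_{\Ext_1(b,s)}$. This gives
\[
 \E_wP_{\Ext_1(b,\Ext_2(x,w))}\preceq G_b+2\gamma+L^{(2)}_{x\mid b}/\gamma,
\]
for a list $(L^{(2)}_{x\mid b})_x$ of size $2^{O(\log^3n)}$. By~\eqref{eq:merge}, the matrices $M_{x,y}=\E_{w,\zeta}L_{p(\zeta)}$ satisfy~\eqref{eq:hyp} with $S_b=8L_b^{(1)}$ and $S_{x\mid b}=4L^{(2)}_{x\mid b}/\gamma$. Lemma~\ref{lem:split} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Let $C$ be a large constant. If $k\le C\theta^{-1}\log n$, or if $n$ is bounded in terms of $\theta$ and $c$, use Theorem~\ref{thm:known}(a). If $C\theta^{-1}\log n<k\le1/\gamma$, use Lemma~\ref{lem:low}.

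Otherwise take $c_0=2c+2$, and let $m$ be the largest multiple of $\log q$ not exceeding $\theta k/8$. Use Lemma~\ref{lem:compose}(2) to compose the condenser of Lemma~\ref{lem:condense} with the extractor of Theorem~\ref{thm:known}(d) at rate $1/(3\ell)$. The result is a strong quantum-proof $(\theta k,10\sqrt{\eta_0})$ extractor with seed length $O(\log n)$ and output length $\Omega(\theta k)$.

Apply it to the source with independent seeds until $(1-\theta)k$ bits have been produced. Before each call, the source has min-entropy at least $\theta k$ given $E$ and the earlier seeds and outputs. So the errors add~\cite[Lemma~A.4]{DPVR}. There are $O_{\theta,c}(1)$ calls, and the total error is $O_{\theta,c}((\log n)^{-c-1})\le\eta$.
\end{proof}

\section{Strong Matrix Samplers}\label{sec:samplers}
In this section $a$ is a power of two and all constants are absolute. We make no attempt to minimize the exponents.

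\subsection{Reducing the alphabet}
We begin with a sampler whose sample count is linear in $a$ and polynomial in the inverse accuracy.

\begin{lemma}\label{lem:alphabet}
Let $K\ge2$ be a power of two, and put $N=aK^{104}$ and $\theta=K^{-8}$. From $m+O(a+\log K)$ random bits one can explicitly generate $Z_1,\dots,Z_N\in\zo^m$ such that
\[
 \PP\bigl[\E_if_i(Z_i)>5\theta\bigr]\le3\cdot2^{-a}
\]
for all mean-zero Hermitian-valued functions $f_i$ with $\norm{f_i}\le1$.
\end{lemma}
\begin{proof}
Let $\Ext$ be the extractor of Theorem~\ref{thm:known}(c) with deficiency $a$, error $\theta$ and output length $m$. Its input length is $m+O(a+\log K)$ and its seed length is $O(\log(aK))$. We take $Z_i=\Ext(x_0,e_i)$, where $x_0$ is uniform and the $e_i$ are generated independently of $x_0$. Theorem~\ref{thm:corr}(1), applied to the test $(I+\E_if_i)/2$, gives
\[
 \PP_{x_0}\bigl[\E_{i,e}f_i(\Ext(x_0,e))>2\theta\bigr]\le2^{-a}.
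\]
Fix $x_0$ and put $H_i(e)=f_i(\Ext(x_0,e))-\E_{e'}f_i(\Ext(x_0,e'))$. These functions have mean zero and norm at most $2$. It remains to ensure that $\PP[\E_iH_i(e_i)>3\theta]\le2\cdot2^{-a}$. If $a\le K$, Lemma~\ref{lem:coarse} with $L=K$ does so. Assume from now on that $a>K$.

\emph{Groups.} Let $s$ be a power of two with $\log a\le s<2\log a$, and put $\ell=a/s$. Divide $[N]$ into $P=\ell K^{54}\le a^{55}$ groups of size $sK^{50}$. In group $u$, generate the $e_i$ with $8s$-wise independence from a string $\sigma_u$ of $O(\log^2a)$ bits. Let $A_u(\sigma_u)$ be the average of $H_i(e_i)$ over the group, and put $\Pi_u=\one[A_u>\theta]$. Then $A_u\preceq\theta+2\Pi_u$. Lemma~\ref{lem:moment}(2) gives
\[
 \E_\sigma\Pi_u(\sigma)\preceq\theta^{-8s}(48K^{-50})^{4s}\le2^{-112s}\le a^{-112}.
\]

\emph{Seeds for the groups.} Let $\Ext'$ be the extractor of Theorem~\ref{thm:known}(c) with deficiency $a$, error $a^{-112}$ and output length $|\sigma_u|$. It has input length $O(a)$ and seed length $O(\log a)$. Put $\sigma_u=\Ext'(x_1,\omega_u)$, where $x_1$ is uniform and $\omega_1,\dots,\omega_P$ are $\ell$-wise independent, uniform, and independent of $x_1$. This takes $O(a)$ random bits.

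Let $V$ be the spectral subspace on which $\E_{u,\omega}\Pi_u(\Ext'(x_1,\omega))$ is at most $2a^{-112}$. By Theorem~\ref{thm:corr}(1), its expected codimension is at most $2^{-a}D$. For every $u$,
\[
 \E_\omega\Pi_u(\Ext'(x_1,\omega))|_V\preceq2Pa^{-112}\le a^{-56}.
\]
Fix $x_1$ and apply Lemma~\ref{lem:hit} on $V$. Since $\theta^{-4}\le a^{32}$, the tail at $\theta$ is at most $4a^{-24\ell}\le2^{-a}$. By~\eqref{eq:interlace}, $\PP[\E_u\Pi_u(\sigma_u)>\theta]\le2\cdot2^{-a}$. This suffices because $\E_iH_i(e_i)\preceq\theta+2\E_u\Pi_u(\sigma_u)$.
\end{proof}

\subsection{A variance-preserving reduction}
For an integer $\kappa\ge1$, put $P_\kappa=a2^{16\kappa}$ and $\Sigma_\kappa=\zo^{88\kappa}$. A \emph{$\kappa$-instance} is a family $F=(F_v)_{v\in[P_\kappa]}$ of Hermitian-valued functions on $\Sigma_\kappa$ with
\[
 \E F_v=0,\qquad\E F_v^2\preceq I,\qquad\norm{F_v}\le2^\kappa.
\]
For an assignment $g\in\Sigma_\kappa^{P_\kappa}$, put $S_F(g)=(aP_\kappa)^{-1/2}\sum_vF_v(g_v)$. Every assignment satisfies
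\begin{equation}\label{eq:trivial}
 S_F(g)\preceq2^{9\kappa}.
\end{equation}

\begin{lemma}\label{lem:round}
Let $\kappa\ge8$, $\kappa'=\lceil2\kappa/3\rceil$ and $L=2^{\kappa'}$. There are explicit maps $\Phi_x:\Sigma_{\kappa'}^{P_{\kappa'}}\to\Sigma_\kappa^{P_\kappa}$, indexed by strings $x$ of $O(a+\kappa)$ bits, with the following property. For every $\kappa$-instance $F$ there are $\kappa'$-instances $F^x$ and Hermitian matrices $\mathcal E_x$ such that
\[
 S_F(\Phi_x(g))\preceq S_{F^x}(g)+\mathcal E_x\quad\text{for all }x,g,\qquad\PP_x[\mathcal E_x>C/L]\le2^{1-a}/L,
\]
where $C$ is an absolute constant. Each coordinate of $\Phi_x(g)$ is computable from $x$ and one coordinate of $g$ in time polynomial in $a+\kappa$.
\end{lemma}
\begin{proof}
\emph{Construction.} Put $K=2^\kappa$, so that $L^{4/3}\le K\le L^{3/2}$. Put $N=L^{44}$ and identify $\Sigma_{\kappa'}$ with $[N]^2$.
\begin{enumerate}
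\item Divide $[P_\kappa]$ into $P_{\kappa'}=aL^{16}$ groups of size $b=(K/L)^{16}$. Note that $K^4\le b\le L^8$. A string $\sigma$ of $O(\kappa)$ bits specifies $152$-wise independent uniform symbols $g_v(\sigma)\in\Sigma_\kappa$ for the members $v$ of a group.
\item A string $\omega$ of $O(\kappa)$ bits specifies pairwise independent uniform strings $\sigma_1(\omega),\dots,\sigma_N(\omega)$.
\item Use $x$ and Lemma~\ref{lem:coarse} to generate a string $\omega_{u,i}$ for each group $u$ and each $i\in[N]$. There are $aL^{60}$ such strings.
\item If $g$ assigns $(i,j)\in[N]^2$ to group $u$, then $\Phi_x(g)$ assigns $g_v(\sigma_j(\omega_{u,i}))$ to each member $v$ of $u$.
\end{enumerate}

\emph{Group sums.} Put $G_u(\sigma)=b^{-1/2}\sum_{v\in u}F_v(g_v(\sigma))$. Then $S_F(\Phi_x(g))$ equals $(aL^8)^{-1}\sum_uG_u$, with each $G_u$ evaluated at its selected string. For uniform $\sigma$,
\[
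 \E G_u=0,\qquad\E G_u^2\preceq I,\qquad\norm{G_u}\le K\sqrt b\le L^6,\qquad\E G_u^{152}\preceq O(1).
\]
The last bound is Lemma~\ref{lem:moment}(2) with $\nu=1/b$ and $M=1$. Let $G_u^\sharp=G_u\one[|G_u|>L/2]$ and $G_u^\flat=G_u-G_u^\sharp$. Then $\E(G_u^\sharp)^2\preceq O(L^{-150})$, and hence $\norm{\E G_u^\flat}=\norm{\E G_u^\sharp}=O(L^{-75})$.

\emph{The large part.} The function $\phi(s)=(2L^{12}s/(L^{12}+s))^{1/2}$ is operator monotone on $[0,\infty)$. It is at least $\sqrt s$ on $[0,L^{12}]$, and $\phi(s)^2\le\min\{2s,2L^{12}\}$. Define
\[
 R_u(\omega)=\phi\Bigl(\sum_jG_u^\sharp(\sigma_j(\omega))^2\Bigr).
\]
Then $R_u(\omega)\succeq|G_u^\sharp(\sigma_j(\omega))|$ for every $j$. Moreover, $\norm{R_u}\le2L^6$ and $\E R_u^2\preceq O(NL^{-150})=O(L^{-106})$, so $\E R_u\preceq O(L^{-53})$. Apply Lemma~\ref{lem:coarse} to the $aL^{60}$ functions $R_u-\E R_u$. The means contribute $O(aL^7)$, and the deviation threshold is $O(L(aL^{-23}+aL^6))$. Thus, for a constant $C_1$,
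\begin{equation}\label{eq:R}
 \PP_x\Bigl[\sum_{u,i}R_u(\omega_{u,i})>C_1aL^7\Bigr]\le2^{-a}/L.
\end{equation}

\emph{The moments of the small part.} Define
\[
 W_u(\omega)=\bigl|\E_jG_u^\flat(\sigma_j(\omega))\bigr|+\bigl|\E_jG_u^\flat(\sigma_j(\omega))^2-\E(G_u^\flat)^2\bigr|,
\]
where $\E_j$ in the second term averages the squares. By pairwise independence, the two terms have second moments at most $O(1/N)$ and $L^4/N$. Hence $\E W_u\preceq O(L^{-20})$. Also $\norm{W_u}\le L^2$. After division by $aL^{60}$, the threshold in Lemma~\ref{lem:coarse} for $W_u-\E W_u$ is $O(L^{-27})$. Writing $\overline W_u=\E_iW_u(\omega_{u,i})$, we obtain for a constant $C_2$ that
\begin{equation}\label{eq:W}
 \PP_x\bigl[\E_u\overline W_u>C_2L^{-20}\bigr]\le2^{-a}/L.
\end{equation}

\emph{The new instance.} Fix $x$. Put $Y_u(i,j)=G_u^\flat(\sigma_j(\omega_{u,i}))$ and $Y_u^\circ=Y_u-\E Y_u$, where expectations are now over $(i,j)$. The definition of $W_u$ gives
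\[
 \E Y_u\preceq\overline W_u,\qquad\E(Y_u^\circ)^2\preceq\E Y_u^2\preceq I+\overline W_u.
\]
Set $T_u=(I+\overline W_u)^{-1/2}$ and $F_u^x=T_uY_u^\circ T_u$. This function has mean zero and norm at most $L$. Since $T_u^2\preceq I$, we have $\E(F_u^x)^2\preceq T_u\,\E(Y_u^\circ)^2\,T_u\preceq I$. So $F^x$ is a $\kappa'$-instance.

\emph{Total error.} We have $Y_u^\circ-F_u^x=(I-T_u)Y_u^\circ+T_uY_u^\circ(I-T_u)$ and $(I-T_u)^2\preceq\overline W_u$. For a unit vector $\psi$, it follows that
\[
 \langle\psi,(Y_u^\circ-F_u^x)\psi\rangle\le2L\langle\psi,\overline W_u\psi\rangle^{1/2}\le L^{-9}+L^{11}\langle\psi,\overline W_u\psi\rangle.
\]
Therefore, for every $(i,j)$,
\[
 G_u(\sigma_j(\omega_{u,i}))\preceq F_u^x(i,j)+\sum_{i'}R_u(\omega_{u,i'})+L^{-9}+2L^{11}\overline W_u.
\]
Sum over the $aL^{16}$ groups and divide by $aL^8$. The required inequality holds with
\[
 \mathcal E_x=\frac1{aL^8}\sum_{u,i}R_u(\omega_{u,i})+\frac1L+2L^{19}\E_u\overline W_u.
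\]
Equations~\eqref{eq:R} and~\eqref{eq:W} give the tail bound, with $C=C_1+1+2C_2$.
\end{proof}

\subsection{Combining the reductions}
\begin{theorem}\label{thm:tracial}
For all $m\ge1$, $0<\delta,\varepsilon\le1/2$ and $0<\alpha\le1/3$, there is a $(\delta,\varepsilon)$ tracial sampler $\zo^r\times\zo^d\to\zo^m$ with
\[
 r=m+O\bigl(\log(1/\delta)\log(1/\alpha)+\log(1/\varepsilon)\bigr),\qquad2^d=O\bigl(\varepsilon^{-2-\alpha}\log(1/\delta)\bigr).
\]
It is computable in time polynomial in $m+\log(1/\delta)+\log(1/\varepsilon)$.
\end{theorem}
\begin{proof}
\emph{Construction.} Let $a$ be the least power of two with $5\cdot2^{-a}\le\delta$. Let $J=O(\log(1/\alpha))$ be the least integer with $\rho:=(2/3)^J\le\alpha/3$. We choose $K=2^{\kappa_0}\ge2$ below.

Use Lemma~\ref{lem:alphabet} to generate strings $Z_{v,e}$ for $v\in[P_{\kappa_0}]$ and $e\in\Sigma_{\kappa_0}$. Put $\kappa_{j+1}=\lceil2\kappa_j/3\rceil$, and stop at the first index $j=j_*$ with $j=J$ or $\kappa_j<8$. For each $j<j_*$, choose an independent map $\Phi_{x_j}$ from Lemma~\ref{lem:round} at level $\kappa_j$. Let
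\[
 g=\Phi_{x_0}\circ\dots\circ\Phi_{x_{j_*-1}}(0).
\]
The samples are $Z_{v,g_v}$ for $v\in[P_{\kappa_0}]$. Their number is $2^d=aK^{16}$.

\emph{Correctness.} Fix tests $M_{v,z}$. Put $f_v(z)=M_{v,z}-\E_{z'}M_{v,z'}$ and $F_v(e)=M_{v,Z_{v,e}}-\E_{e'}M_{v,Z_{v,e'}}$. Both have norm at most one, and $F$ is a $\kappa_0$-instance. The deviation of the sampler is
\[
 \E_{v,e}f_v(Z_{v,e})+K^{-8}S_F(g).
\]
Lemma~\ref{lem:alphabet} controls the first term. For the second, apply Lemma~\ref{lem:round} for $j=0,1,\dots,j_*-1$. The instance at level $\kappa_j$ is determined by the strings $Z_{v,e}$ and $x_{<j}$, so it is independent of $x_j$. The values of $L$ are distinct powers of two, and their reciprocals sum to at most one. Since $\kappa_{j+1}-2\le\frac23(\kappa_j-2)$, we have $\kappa_{j_*}\le8+\rho\kappa_0$. By~\eqref{eq:trivial} and~\eqref{eq:union},
\[
 \PP\bigl[S_F(g)>C+2^{72}K^{9\rho}\bigr]\le2\cdot2^{-a}.
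\]
So the construction is a $(5\cdot2^{-a},C'K^{9\rho-8})$ tracial sampler, for an absolute constant $C'$.

\emph{Parameters.} Let $K\ge2$ be the least power of two with $C'K^{9\rho-8}\le\varepsilon$. Since $\rho\le1/9$, we have $16/(8-9\rho)\le2+3\rho\le2+\alpha$. Thus $K^{16}=O(\varepsilon^{-2-\alpha})$. Because $\kappa_{j+1}\le3\kappa_j/4$, the number of random bits is
\[
 m+O(a+\kappa_0)+\sum_{j<j_*}O(a+\kappa_j)=m+O(Ja+\log(1/\varepsilon)).
\]
Computing one sample takes one coordinate of each map $\Phi_{x_j}$ and one string $Z_{v,e}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sampler}]
Take a $(\delta/(2D),\varepsilon/2)$ tracial sampler from Theorem~\ref{thm:tracial} and apply Theorem~\ref{thm:corr}(3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:deficiency}]
Apply Theorem~\ref{thm:tracial} with $\delta=2^{-a}\eta^2/64$ and $\varepsilon=\eta/2$. Choose $m=n-O(\bar a\log(1/\alpha))$ so that $r\le n$; if this is not positive, output the empty string. A tracial sampler keeps its parameters when we add input bits that it ignores, so we may assume $r=n$. Theorem~\ref{thm:corr}(2) bounds the extraction error by $\eta/2+4\sqrt{2^a\delta}=\eta$.
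\end{proof}

\end{document}
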